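\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cov}{\mathsf{c}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Sharp Weyl law under a lower Ricci curvature bound}
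\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Weyl's law with the optimal remainder $O(\lambda^{(n-1)/2})$ on every compact non-collapsed $\RCD(K,n)$ space without boundary. The constant depends only on the dimension, the lower Ricci bound and the diameter. In particular the theorem of Levitan, Avakumovi\'c and H\"ormander holds uniformly on Gromov's precompact class of closed manifolds, with no lower bound on the volume. As an application we remove the logarithm from Courant's remainder estimate for all convex domains. The proof does not use the wave equation.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main results}

An $\RCD(K,n)$ space is \textit{non-collapsed} if its reference measure is the Hausdorff measure $\HH^n$ \cite{DG2}. Honda \cite{Honda} characterized the compact ones by studying the embedding in $L^2$ via the heat kernel. His conjectures and results have since been settled or extended in \cite{BGHZ,BG,Ren}. Behind Honda's argument lies the fact that, to leading order, high frequency eigenfunctions see the measure $\HH^n$. In this paper we determine how accurately they see it.

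Let $(X,\dist,\HH^n)$ be a compact non-collapsed $\RCD(K,n)$ space with $n\ge2$. Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta$, with real orthonormal eigenfunctions $\varphi_j$, and put
\[
N(\lambda):=\#\{j:\lambda_j\le\lambda\},\qquad W_n:=\frac{\omega_n}{(2\pi)^n},
\]
where $\omega_n$ is the volume of the unit ball in $\R^n$. Ambrosio-Honda-Tewodrose \cite{AHT} and Zhang-Zhu \cite{ZZ} proved that
\begin{equation}\label{eq:weak}
N(\lambda)=W_n\HH^n(X)\lambda^{n/2}+o(\lambda^{n/2}).
\end{equation}

On a fixed smooth closed manifold the remainder is $O(\lambda^{(n-1)/2})$, by the theorem of Levitan, Avakumovi\'c and H\"ormander \cite{Le,Av,Hor}. The round sphere shows that this order is optimal. The classical proofs use a parametrix, and their constants depend on the injectivity radius and on derivatives of the metric. The extensions to irregular coefficients \cite{Iv,BI} still ask for a modulus of continuity of the first derivatives. A lower Ricci bound controls none of these data, and the uniform estimates which it is known to give, such as those of \cite{LY}, lose a multiplicative constant.

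Our main result shows that a lower Ricci bound is nevertheless enough. We say that $X$ is \textit{without boundary} if no tangent cone is a half-space, and we denote by $\cov(X)$ the least number of unit balls which cover $X$.

\begin{theorem}[Sharp Weyl law]\label{thm:main}
Let $(X,\dist,\HH^n)$ be a compact non-collapsed $\RCD(-(n-1),n)$ space without boundary. Then for all $\lambda\ge1$
\begin{equation}\label{eq:main}
\left|N(\lambda)-W_n\HH^n(X)\lambda^{n/2}\right|\le C(n)\,\cov(X)\,\lambda^{(n-1)/2}.
\end{equation}
More generally, for every $1$-Lipschitz function $f:X\to[-1,1]$,
\begin{equation}\label{eq:mainf}
\Bigg|\sum_{\lambda_j\le\lambda}\int_Xf\varphi_j^2\di\HH^n-W_n\lambda^{n/2}\int_Xf\di\HH^n\Bigg|\le C(n)\,\cov(X)\,\lambda^{(n-1)/2}.
\end{equation}
\end{theorem}

After scaling, the theorem applies to all compact non-collapsed Ricci limit spaces and all compact Alexandrov spaces without boundary. These may have dense singular sets, and to our knowledge no rate in (\ref{eq:weak}) was available for them. Moreover, \textit{no lower bound on the volume is assumed}. Since the Bishop-Gromov inequality bounds $\cov(X)$ in terms of the diameter, we obtain the following for smooth manifolds.

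\begin{corollary}\label{cor:mfd}
Let $M^n$ be a closed Riemannian manifold of diameter at most $D$. If $\mathrm{Ric}\ge-(n-1)$, then
\[
\left|N(\lambda)-W_n\mathrm{vol}(M)\lambda^{n/2}\right|\le C(n,D)\lambda^{(n-1)/2}\qquad\forall\lambda\ge1.
\]
If $\mathrm{Ric}\ge0$, then the left hand side is at most $C(n)(1+D\sqrt\lambda)^{n-1}$ for all $\lambda\ge0$.
\end{corollary}

The same bounds follow for the multiplicity of an eigenvalue $\lambda$. In terms of individual eigenvalues, the theorem says that the volume determines every frequency up to an additive constant.

\begin{corollary}\label{cor:eig}
In the setting of Theorem \ref{thm:main}, assume that $\HH^n(B_1(x))\ge v>0$ for all $x\in X$. Then
\[
\Bigg|\sqrt{\lambda_k}-2\pi\left(\frac{k}{\omega_n\HH^n(X)}\right)^{1/n}\Bigg|\le\frac{C(n)}{v}\qquad\forall k\ge0.
\]
\end{corollary}

Thin flat tori show that the order $1/v$ is optimal.

We do not treat general $\RCD$ spaces with boundary, but we do treat their model examples, the convex bodies. For smooth domains the sharp remainder is classical \cite{Se}. For Lipschitz domains, and so for general convex ones, the standard estimate is Courant's $O(\lambda^{(n-1)/2}\log\lambda)$; see \cite{Co,NS}, and \cite{FL} for recent results on Riesz means.

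\begin{theorem}[Convex bodies]\label{thm:convex}
Let $\Omega\subset\R^n$ be a bounded open convex set of diameter $D$. Then both the Dirichlet and the Neumann counting functions satisfy
\[
\left|N(\lambda)-W_n|\Omega|\lambda^{n/2}\right|\le C(n)(1+D\sqrt\lambda)^{n-1}\qquad\forall\lambda\ge0.
\]
\end{theorem}

\subsection{Key idea; pull-back metric via spectral projection}

The heat kernel embedding \cite{BBG,AHPT} induces the metric $g_t=\sum_je^{-2\lambda_jt}\di\varphi_j\otimes\di\varphi_j$. We replace the weight $e^{-2\lambda_jt}$ by a sharp cut-off, and compare the trace of the resulting metric with a Riesz mean of the spectral function:
\begin{equation}\label{eq:e}
e_\lambda:=\sum_{\lambda_j\le\lambda}\left(n(\lambda-\lambda_j)\varphi_j^2-2|\nabla\varphi_j|^2\right).
\end{equation}
The analogous function on $\R^n$ vanishes. An estimate $\int e_\lambda=O(\lambda^{(n+1)/2})$ is an approximate differential equation for $\int_0^\lambda N$, and integrating it gives (\ref{eq:main}). We prove this estimate in three steps.

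First, the integration by parts formula for $g_t$ in \cite{Honda} comes from a Rellich identity which holds for each pair of eigenfunctions. We apply that identity in a narrow spectral window, with a multiplier of Morawetz type (cf.\ \cite{PV}) built from harmonic coordinates. The errors involve the Hessian of the coordinates, which is only in $L^2$. We therefore include them in the norm on the window, and show that few eigenfunctions make them large.

Second, we use a sum rule of the kind known from universal eigenvalue inequalities \cite{HS}. It bounds the integral of $e_\lambda$ by Hilbert-Schmidt norms of commutators of the spectral projection with coordinate vector fields. By the first step, an almost Euclidean ball of radius $r\ge\lambda^{-1/2}$ contributes $O((r\sqrt\lambda)^{n-1})$ to $\lambda^{-1}\int e_\lambda$.

Third, we cover $X$ by almost Euclidean balls and balls of radius $\lambda^{-1/2}$, in such a way that $\sum r^{n-1}\le C(n)\cov(X)$ however small the volume is.

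Section \ref{sec:pre} collects what we need on $\RCD$ spaces. The first two steps are carried out in Section \ref{sec:local} and the third in Section \ref{sec:cover}. The results stated above are proved in Section \ref{sec:proof}.

\section{$\RCD(K,N)$ spaces}\label{sec:pre}
\subsection{Conventions}

We refer to \cite{Honda,G3} for the definitions. On a non-collapsed space we write $\meas=\HH^n$, integrals are taken with respect to $\meas$, and $\|\cdot\|$ is the $L^2$-norm. The tangent module then has dimension $n$, and the Bishop inequality holds \cite{DG2}. We freely use the Bishop-Gromov and Poincar\'e inequalities. Convergence of spaces means pointed measured Gromov-Hausdorff convergence, after normalizing the measure of the unit ball. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$, as are the constants in $O(\cdot)$.

In the next two subsections $X$ is a compact non-collapsed $\RCD(-(n-1),n)$ space.

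\subsection{Heat kernel}

Let $h_t$ be the heat flow and $p$ its kernel. By \cite{JLZ},
\begin{equation}\label{eq:gauss}
p(x,y,1)+|\nabla_xp(x,y,1)|\le\frac{C}{\meas(B_1(x))}e^{-\dist^2(x,y)/5}.
\end{equation}
Put $\KK F(x):=\int e^{-\dist^2(x,y)/5}F(y)\di\meas(y)$. Since $\KK1(x)\le C\meas(B_1(x))\le C$, the operator $\KK$ has norm at most $C$ on $L^2$.

For a finite linear combination $\psi$ of eigenfunctions put $J\psi:=(\psi,\nabla\psi,\Delta\psi)$. In a measurable orthonormal frame this is a bounded function with values in $\R^{n+2}$. Parseval's identity in the variable $y$ and (\ref{eq:gauss}) give
\begin{equation}\label{eq:crude}
\sum_{\lambda_j\le2}|J\varphi_j|^2(x)\le\frac{C}{\meas(B_1(x))}\qquad\text{for $\meas$-a.e. }x.
\end{equation}
We also recall from \cite{AHT} that, on a fixed $X$,
\begin{equation}\label{eq:short}
(4\pi t)^{n/2}p(x,x,t)\to1\quad\text{boundedly and $\meas$-a.e. as }t\to0^+.
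\end{equation}

\subsection{Second order differential structure}

We use two facts from \cite{G3}. On an $\RCD(K,n)$ space, every $w\in D(\Delta)$ satisfies
\begin{equation}\label{eq:boch}
\int|\Hess w|^2\le\int\left((\Delta w)^2-K|\nabla w|^2\right).
\end{equation}
If $w,w'\in D(\Delta)$ are Lipschitz, then $\langle\nabla w,\nabla w'\rangle\in H^{1,2}$, with differential $\Hess w(\nabla w',\cdot)+\Hess w'(\nabla w,\cdot)$.

Call a vector field \textit{admissible} if it is a finite sum $Z=\sum F_i\nabla w_i$, where $F_i\in H^{1,2}\cap L^\infty$ and the $w_i\in D(\Delta)$ are Lipschitz. We write $Z\psi:=\langle Z,\nabla\psi\rangle$ and, with $\odot$ the symmetrized product,
\[
\dv Z=\sum\left(\langle\nabla F_i,\nabla w_i\rangle+F_i\Delta w_i\right),\qquad\nabla^sZ=\sum\left(\di F_i\odot\di w_i+F_i\Hess w_i\right).
\]
Thanks to the cut-off functions of \cite[Lem.3.1]{MN}, the $w_i$ need only be defined near $\supp F_i$.

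\begin{lemma}[Rellich identity]\label{lem:rellich}
If $Z$ is admissible and $\phi,\psi$ are finite linear combinations of eigenfunctions, then
\[
\int\left(\Delta\phi\,Z\psi+\Delta\psi\,Z\phi\right)=\int\left(\dv Z\,\langle\nabla\phi,\nabla\psi\rangle-2\nabla^sZ(\nabla\phi,\nabla\psi)\right).
\]
\end{lemma}
\begin{proof}
By the product rule,
\[
\langle\nabla\phi,\nabla(Z\psi)\rangle+\langle\nabla\psi,\nabla(Z\phi)\rangle=2\nabla^sZ(\nabla\phi,\nabla\psi)+Z\langle\nabla\phi,\nabla\psi\rangle.
\]
Integrate both sides by parts.
\end{proof}

Taking $\phi=\psi=\varphi_j$ and summing with the weights $e^{-2\lambda_jt}$ gives back Honda's formula for $g_t$.

\subsection{Splitting maps and regular balls}

For a map $u$ with values in $\R^k$ we denote by $a=(\langle\nabla u_i,\nabla u_j\rangle)_{ij}$ its Gram matrix. We will use the following known results.

\begin{enumerate}
\item[(S1)] An $\RCD(0,n)$ space which contains a line splits off $\R$, and the dimension bound of the other factor drops by one \cite{G1}. A function $b$ with $\Delta b=0$ and $|\nabla b|=1$ is the coordinate of such a splitting \cite{ABS}.
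\item[(S2)] If $\meas(B_r(y))/r^n$ does not depend on $r$ in an $\RCD(0,n)$ space, then the space is a metric cone with vertex $y$ \cite{DG1}.
\item[(S3)] Let pointed $\RCD(-\epsilon_i,n)$ spaces $(X_i,o_i)$ converge to $Y$, where $\epsilon_i\to0$. If $Y=\R^k$, then there are harmonic maps $B_{20}(o_i)\to\R^k$ with gradients bounded by $C$, which converge uniformly to the coordinates and satisfy $\fint_{B_{20}(o_i)}(|a-I|+|\Hess u|^2)\to0$. Conversely, suppose that uniformly Lipschitz harmonic maps to $\R^k$ vanish at $o_i$, are defined on balls whose radii tend to infinity, and satisfy $\fint_{B_r(o_i)}|a-I|\to0$ for every $r$. Then a subsequence converges to the projection of a splitting $Y=\R^k\times Y'$. See \cite{AH,BPS}.
\item[(S4)] If non-collapsed $\RCD(K,n)$ spaces converge to a space of Hausdorff dimension $n$, then the limit is non-collapsed and the measures $\HH^n$ converge \cite[Th.1.2]{DG2}. If moreover the spaces are without boundary, then so is the limit \cite[Th.1.6]{BNS}.
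\end{enumerate}

\begin{definition}[Regular balls]
Let $\delta\in(0,1)$. A pair $(x,R)$ is \textit{$\delta$-regular} if
\[
\HH^n(B_{R/\delta}(x))\ge(1-\delta)\omega_n(R/\delta)^n.
\]
\end{definition}

If $\delta$ is small and the curvature bound is almost nonnegative at the scale $R/\delta$, then all balls in $B_{100R}(x)$ have almost maximal volume. Hence they are Gromov-Hausdorff close to Euclidean balls \cite{DG2}. Thus (S3) and the transformation theorem \cite[Prop.3.13]{BNS}, which goes back to \cite{CN,CJN}, give the following.

\begin{theorem}[Transformation theorem]\label{thm:transf}
For every $\epsilon>0$ there is $\delta=\delta(n,\epsilon)\in(0,1/100)$ with the following property. Let $X$ be a non-collapsed $\RCD(-(n-1)\delta^4R^{-2},n)$ space and let $(o,R)$ be $\delta$-regular. Then there is a harmonic map $u:B_{20R}(o)\to\R^n$ with $u(o)=0$, $|\nabla u|\le C$ and
\[
\fint_{B_{20R}(o)}\left(|a-I|+R^2|\Hess u|^2\right)\le\epsilon.
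\]
Moreover, for all $y\in B_{10R}(o)$ and $r\le R$ there is an invertible matrix $T$ with $\fint_{B_r(y)}|TaT^t-I|\le\epsilon$.
\end{theorem}

The matrix $a$ may degenerate. The next lemma, proved by a standard argument of Gurov-Reshetnyak type, shows that it rarely does.

\begin{lemma}\label{lem:nondeg}
Let $s$ be the least eigenvalue of $a$. If $\epsilon=\epsilon(n)$ is small enough, then
\begin{equation}\label{eq:nondeg}
\meas\left(B_{5R}(o)\cap\{s<\sigma\}\right)\le C\sigma^{24}R^n\qquad\forall\sigma>0.
\end{equation}
\end{lemma}
\begin{proof}
Let $s_T$ be the least eigenvalue of $(T^tT)^{-1}$. Then $|s-s_T|\le|TaT^t-I|s_T$. Take a system of dyadic cubes \cite{Ch} whose top cubes have diameter comparable to $R$ and less than $R$. Consider the top cubes which meet $B_{5R}(o)$, together with their descendants. Writing $s_Q$ for the mean of $s$ on such a cube, we get
\[
\fint_Q|s-s_Q|\le C_0\epsilon s_Q,\qquad C_0=C_0(n).
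\]
For small $\epsilon$ it follows that $s_{Q'}\ge s_Q/2$ whenever $Q'$ is a child of $Q$. Also $s_Q\ge1/2$ on the top cubes.

The maximal subcubes $Q'\subset Q$ with $s_{Q'}<s_Q/2$ have total measure at most $2C_0\epsilon\meas(Q)$ and satisfy $s_{Q'}\ge s_Q/4$. Outside them, $s\ge s_Q/2$ almost everywhere. Iterating $k$ times, we find that $s\ge4^{-k}$ outside a set of measure $C(2C_0\epsilon)^kR^n$. It suffices to require $2C_0\epsilon\le4^{-24}$.
\end{proof}

From now on we fix this $\epsilon$ and the corresponding $\delta=\delta(n)$, and \textit{regular} means $\delta$-regular.

\section{Eigenfunctions on a regular ball}\label{sec:local}

In this section we normalize $\lambda=1$. We assume that $R\ge1$, that $X$ is a compact non-collapsed $\RCD(-(n-1)\delta^4R^{-2},n)$ space, and that $(o,R)$ is regular. We write $B_r:=B_r(o)$ and take $u,a,s$ as above. Note that $\meas(B_1(x))\ge c$ for $x\in B_{5R}$, so the right hand side of (\ref{eq:crude}) is bounded there.

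By \cite[Lem.3.1]{MN} there is a cut-off function $\xi$ which equals $1$ on $B_{2R}$, vanishes outside $B_{4R}$ and satisfies $R|\nabla\xi|+R^2|\Delta\xi|\le C$. Put $v_i:=\xi u_i$, so that $|\nabla v_i|+R|\Delta v_i|\le C$. Let $\zeta:X\to[0,1]$ be $R^{-1}$-Lipschitz, equal to $1$ on $B_{4R}$ and to $0$ outside $B_{5R}$. Define
\[
V_0:=|\Hess u|+|\Hess v|+R^{-1},\qquad V:=\zeta^2V_0.
\]
By Theorem \ref{thm:transf} and (\ref{eq:boch}),
\begin{equation}\label{eq:V}
\int_{B_{5R}}V_0^2\le CR^{n-2},\qquad|\nabla a|+|\nabla s|\le CV_0\quad\text{on }B_{5R}.
\end{equation}
Finally, fix a nondecreasing Lipschitz function $\vartheta$ which is $0$ on $[0,1/2]$ and $1$ on $[1,\infty)$.

\subsection{Spectral windows}

For $\eta\in[1/R,1]$ let $\mathcal E_\eta$ be the span of the $\varphi_j$ with $|\lambda_j-1|\le\eta$. We equip it with the norm
\[
\|\psi\|_\eta^2:=\eta\|\psi\|^2+\int V|J\psi|^2.
\]
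For $\psi\in\mathcal E_\eta$ we have $\|J\psi\|\le C\|\psi\|$ and $\|\Delta\psi+\psi\|\le\eta\|\psi\|$.

\begin{lemma}\label{lem:mor}
For all $\psi\in\mathcal E_\eta$, $x\in B_{5R}$ and $\sigma\in(0,1]$,
\[
\KK\left(\zeta^31_{\{s\ge\sigma\}}\psi^2\right)(x)\le C\sigma^{-5/2}\|\psi\|_\eta^2.
\]
\end{lemma}
\begin{proof}
Put $F:=\Delta\psi+\psi$ and $\kappa:=\zeta^3\vartheta(s/\sigma)$. Then $|\nabla\kappa|+\kappa|\Hess u|\le CV/\sigma$. All the errors below will be bounded by
\[
\mathcal R:=\sigma^{-1}\int\left(V|J\psi|^2+|F|(|\psi|+|\nabla\psi|)\right)\le C\sigma^{-1}\|\psi\|_\eta^2.
\]
For $L\ge1$ let $\beta(z):=(L^2+|z-u(x)|^2)^{1/2}$ on $\R^n$. Then $D^2\beta\ge L^2\beta^{-3}I$, and $|D^k\beta|\le C\beta^{1-k}$ for $k\le4$. Below, functions on $\R^n$ are composed with $u$, their subscripts denote partial derivatives, and repeated indices are summed.

Let $Z:=\kappa\beta_i\nabla u_i$. Then $|Z|\le C$ and
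\[
\nabla^sZ=\kappa\beta_{ij}\di u_i\otimes\di u_j+O(V/\sigma),\qquad\dv Z=\kappa\beta_{ij}a_{ij}+O(V/\sigma).
\]
Since the tangent module has dimension $n$, we have $\sum_i\langle\nabla u_i,\nabla\psi\rangle^2\ge s|\nabla\psi|^2$. Moreover $s\ge\sigma/2$ where $\kappa\ne0$. Lemma \ref{lem:rellich} with $\phi=\psi$ reads
\[
2\int\nabla^sZ(\nabla\psi,\nabla\psi)=\int\dv Z\,(|\nabla\psi|^2-\psi^2)-2\int F\,Z\psi.
\]
Hence
\begin{equation}\label{eq:m1}
\sigma L^2\int\kappa\beta^{-3}|\nabla\psi|^2\le\int\kappa\beta_{ij}a_{ij}(|\nabla\psi|^2-\psi^2)+C\mathcal R.
\end{equation}

For every $G\in H^{1,2}\cap L^\infty$,
\[
\int G(|\nabla\psi|^2-\psi^2)=-\int GF\psi-\frac12\int\langle\nabla G,\nabla\psi^2\rangle.
\]
Take $G=\kappa P\Gamma$, where $\Gamma$ is smooth on $\R^n$ and $P$ is either $1$ or an entry of $a$. Then $\nabla G=\kappa P\Gamma_k\nabla u_k+O(\|\Gamma\|_{C^1}V/\sigma)$. The first term is an admissible vector field, so we may integrate it by parts once more. This gives
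\begin{equation}\label{eq:m2}
\int\kappa P\Gamma(|\nabla\psi|^2-\psi^2)=\frac12\int\kappa P\Gamma_{kl}a_{kl}\psi^2+O(\|\Gamma\|_{C^1}\mathcal R).
\end{equation}

Let $\mathcal I:=\int\kappa\beta^{-3}\psi^2$. By (\ref{eq:m2}) with $\Gamma=\beta_{ij}$, the right hand side of (\ref{eq:m1}) is at most $C\mathcal I+C\mathcal R$. By (\ref{eq:m2}) with $\Gamma=\beta^{-3}$,
\[
\mathcal I\le\int\kappa\beta^{-3}|\nabla\psi|^2+CL^{-2}\mathcal I+CL^{-3}\mathcal R.
\]
Together these give $\sigma L^2\mathcal I\le C_1(\mathcal I+\mathcal R)$ for some $C_1=C_1(n)\ge1$. Choosing $L^2=2C_1/\sigma$, we obtain
\begin{equation}\label{eq:m3}
\int\kappa\beta^{-3}\psi^2\le\mathcal R.
\end{equation}
Finally, $\beta(u(y))\le L+C\dist(x,y)$ for $y\in B_{5R}$. Thus $e^{-\dist^2(x,y)/5}\le CL^3\beta(u(y))^{-3}$, and the lemma follows.
\end{proof}

Choose an $L^2$-orthonormal basis $\{\psi_i\}$ of $\mathcal E_\eta$ which diagonalizes the quadratic form $\int V|J\psi|^2$. Put
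\[
w_i:=\int V|J\psi_i|^2,\qquad S:=\sum_i\frac{|J\psi_i|^2}{\eta+w_i}\in L^\infty.
\]
Then $S(x)$ is the squared Hilbert-Schmidt norm of the map $\psi\mapsto J\psi(x)$ from $(\mathcal E_\eta,\|\cdot\|_\eta)$ to $\R^{n+2}$. In particular, almost everywhere,
\begin{equation}\label{eq:S}
\sup_{\|\psi\|_\eta\le1}|J\psi|^2\le S\le(n+2)\sup_{\|\psi\|_\eta\le1}|J\psi|^2.
\end{equation}

\begin{proposition}\label{prop:S}
We have $\int(\zeta^3S)^4\le CR^n$.
\end{proposition}
\begin{proof}
Let $\|\psi\|_\eta\le1$, so that $\|\psi\|^2\le1/\eta\le R$. The functions $\psi-e\,h_1\psi$ and $\Delta\psi+\psi$ belong to $\mathcal E_\eta$ and have $L^2$-norm at most $C\eta\|\psi\|\le C$. Apply (\ref{eq:crude}) to them and (\ref{eq:gauss}) to $h_1\psi$. We get $|J\psi|^2\le C\KK(\psi^2)+C$ on $B_{5R}$. Since $\zeta^3(x)\le\zeta^3(y)+3\dist(x,y)/R$ and $\|\psi\|^2\le R$, it follows that
\[
\zeta^3|J\psi|^2\le C\KK(\zeta^3\psi^2)+C.
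\]
On $\{s\ge\sigma\}$ we use Lemma \ref{lem:mor}. On $\{s<\sigma\}$ we use $\psi^2\le(\sigma/s)^{5/2}S$. With $\hat S:=\zeta^3S$, (\ref{eq:S}) then gives
\[
\hat S\le C\sigma^{-5/2}+C\sigma^{5/2}\KK(s^{-5/2}\hat S)\qquad\forall\sigma\in(0,1].
\]
Optimizing $\sigma$ at each point yields $\hat S^2\le C+C\KK(s^{-5/2}\hat S)$. Therefore
\[
\int\hat S^4\le CR^n+C\int s^{-5}\hat S^2\le CR^n+C\left(\int_{B_{5R}}s^{-10}\right)^{1/2}\left(\int\hat S^4\right)^{1/2}.
\]
By (\ref{eq:nondeg}), $\int_{B_{5R}}s^{-10}\le CR^n$. Since $\hat S$ is bounded, the claim follows.
\end{proof}

\begin{corollary}\label{cor:window}
We have
\begin{equation}\label{eq:w1}
\sum_i\min\{w_i/\eta,1\}^2\le C(\eta R)^{-1/2}R^{n-1}.
\end{equation}
Moreover, if $A\subset B_{4R}$ and $\meas(A)\le C\tau R^n$, then
\begin{equation}\label{eq:w2}
\sum_{|\lambda_j-1|\le\eta}\int_A|J\varphi_j|^2\le C\left((\eta R)^{-1/2}+\eta R\,\tau^{3/4}\right)R^{n-1}.
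\end{equation}
\end{corollary}
\begin{proof}
H\"older's inequality gives $w_i^{3/2}\le C\int V^{3/2}|J\psi_i|^2$. Also $\min\{t,1\}^2\le2t^{3/2}/(1+t)$ for $t\ge0$. Hence, by (\ref{eq:V}) and Proposition \ref{prop:S}, the left hand side of (\ref{eq:w1}) is at most
\[
2\eta^{-1/2}\sum_i\frac{w_i^{3/2}}{\eta+w_i}\le C\eta^{-1/2}\int V_0^{3/2}\zeta^3S\le C\eta^{-1/2}R^{3(n-2)/4}R^{n/4}.
\]
This is (\ref{eq:w1}).

The left hand side of (\ref{eq:w2}) equals $\sum_i\int_A|J\psi_i|^2$, which is at most
\[
C\#\{i:w_i>\eta\}+2\eta\int_AS.
\]
We bound the first term by (\ref{eq:w1}), and the second by Proposition \ref{prop:S} and H\"older's inequality.
\end{proof}

\subsection{Commutators with the spectral projection}

For an admissible vector field $Z$ consider the antisymmetric form
\begin{equation}\label{eq:D}
\mathcal D^Z(\phi,\psi):=\frac12\int(\psi\,Z\phi-\phi\,Z\psi)=\int\psi\left(Z\phi+\tfrac12\phi\dv Z\right),
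\end{equation}
and put $d^Z_{jk}:=\mathcal D^Z(\varphi_j,\varphi_k)$. For $\tau\in[1/R,1]$ we say that $Z$ is \textit{$\tau$-controlled} if there is a Borel set $A\subset B_{4R}$ such that
\[
\meas(A)\le C\tau R^n,\qquad|Z|\le C1_A,\qquad|\dv Z|+|\nabla^sZ|\le CV1_A.
\]
For instance, $\nabla v_i$ is $1$-controlled.

\begin{proposition}\label{prop:comm}
If $Z$ is $\tau$-controlled, then
\[
\sum_{\lambda_j\le1<\lambda_k}(d^Z_{jk})^2\le C\tau^{1/4}R^{n-1}.
\]
\end{proposition}
\begin{proof}
We drop the superscript $Z$. Let $\mathcal C(\phi,\psi):=\mathcal D(\Delta\phi,\psi)-\mathcal D(\phi,\Delta\psi)$, so that $\mathcal C(\varphi_j,\varphi_k)=(\lambda_k-\lambda_j)d_{jk}$. By (\ref{eq:D}),
\[
\mathcal C(\phi,\psi)=-\int(\Delta\phi\,Z\psi+\Delta\psi\,Z\phi)-\frac12\int\dv Z\,(\psi\Delta\phi+\phi\Delta\psi).
\]
Hence Lemma \ref{lem:rellich} gives
\begin{equation}\label{eq:C}
|\mathcal C(\phi,\psi)|\le C\int V|J\phi||J\psi|.
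\end{equation}
Put $\eta_0:=\tau^{-1/2}/R\in[1/R,1]$. We divide the pairs $(j,k)$ into three ranges according to the size of $\mu_{jk}:=\max\{1-\lambda_j,\lambda_k-1\}\le\lambda_k-\lambda_j$.

\smallskip
\textit{The range $\mu_{jk}\le\eta_0$.} The matrix $(d_{jk})$ is the antisymmetric part of $(\int\varphi_kZ\varphi_j)$. By Bessel's inequality and (\ref{eq:w2}), this range contributes at most
\[
C\sum_{|\lambda_j-1|\le\eta_0}\int_A|\nabla\varphi_j|^2\le C\tau^{1/4}R^{n-1}.
\]

\textit{The range $\eta_0<\mu_{jk}\le1$.} Let $\eta=2^{-m}\in(\eta_0,1]$. The pairs with $\eta/2<\mu_{jk}\le\eta$ contribute at most $4\eta^{-2}\sum_{i,i'}\mathcal C(\psi_i,\psi_{i'})^2$, where $\{\psi_i\}$ is the basis of $\mathcal E_\eta$ chosen above.

In the definition of $\mathcal C$ we may replace $\Delta$ by $\Delta+1$. Thus $|\mathcal C(\phi,\psi)|\le C\eta\|\phi\|\|\psi\|$ on $\mathcal E_\eta$, and each row and each column of $(\mathcal C(\psi_i,\psi_{i'}))$ has square sum at most $C\eta^2$. We use this for the rows and columns with $w_i>\eta$.

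By (\ref{eq:C}) and the Cauchy-Schwarz inequality, $\mathcal C(\psi_i,\psi_{i'})=\sqrt{w_iw_{i'}}M_{ii'}$ for a matrix $M$ of operator norm at most $C$. So the remaining entries have square sum at most
\[
\sum_{w_i,w_{i'}\le\eta}\frac{w_i^2+w_{i'}^2}{2}M_{ii'}^2\le C\sum_{w_i\le\eta}w_i^2.
\]
By (\ref{eq:w1}), the pairs under consideration therefore contribute at most $C(\eta R)^{-1/2}R^{n-1}$. The sum over $m$ is at most $C(\eta_0R)^{-1/2}R^{n-1}=C\tau^{1/4}R^{n-1}$.

\smallskip
\textit{The range $\mu_{jk}>1$, that is, $\lambda_k>2$.} Fix $j$ and let $\psi:=\sum_k(\lambda_k-\lambda_j)^{-1}d_{jk}\varphi_k$, summed over finitely many such $k$. Then $\|J\psi\|^2\le C\sum_kd_{jk}^2$ and $\sum_kd_{jk}^2=\mathcal C(\varphi_j,\psi)$. So (\ref{eq:C}) gives $\sum_kd_{jk}^2\le C\int V^2|J\varphi_j|^2$. By (\ref{eq:crude}) and (\ref{eq:V}), the sum over $j$ is at most $CR^{n-2}\le C\tau R^{n-1}$.
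\end{proof}

\subsection{A sum rule}

We can now estimate the function $e_1$ defined in (\ref{eq:e}).

\begin{theorem}[Local estimate]\label{thm:local}
Let $\chi$ be a Lipschitz function which vanishes outside $B_{2R}$ and satisfies $|\chi|+R|\nabla\chi|\le C$. Then
\[
\left|\int\chi e_1\right|\le CR^{n-1}.
\]
\end{theorem}
\begin{proof}
Let $Z$ be $\tau$-controlled with $A\subset B_{2R}$, and let $w$ be one of the functions $v_i$. Note that $\Delta w=0$ on $A$. Put $w_{jk}:=\int w\varphi_j\varphi_k$. Integration by parts gives
\[
2d^{\nabla w}_{jk}=(\lambda_j-\lambda_k)w_{jk},\qquad\int(Zw)\varphi_j^2=-2\mathcal D^Z(\varphi_j,w\varphi_j).
\]
Thus, by Parseval's identity,
\begin{align*}
\int(Zw)\varphi_j^2&=-2\sum_kd^Z_{jk}w_{jk},\\
2\int\left(Z\varphi_j+\tfrac12\varphi_j\dv Z\right)\langle\nabla w,\nabla\varphi_j\rangle&=\sum_k(\lambda_j-\lambda_k)d^Z_{jk}w_{jk}.
\end{align*}
Multiply the first identity by $1-\lambda_j$, subtract the second, and sum over $\lambda_j\le1$. The right hand side becomes
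\[
\sum_{\lambda_j\le1}\sum_k(\lambda_j+\lambda_k-2)d^Z_{jk}w_{jk}.
\]
The summand is antisymmetric in $(j,k)$, so only the terms with $\lambda_k>1$ survive. For these, $|\lambda_j+\lambda_k-2|\le\lambda_k-\lambda_j$, and the summand is bounded by $2|d^Z_{jk}||d^{\nabla w}_{jk}|$. We apply Proposition \ref{prop:comm} to both $Z$ and $\nabla w$. On the left hand side, by (\ref{eq:crude}) and (\ref{eq:V}), the terms containing $\dv Z$ add up to at most $C\int_AV\le C\tau^{1/2}R^{n-1}$. We conclude that
\begin{equation}\label{eq:sumrule}
\Bigg|\sum_{\lambda_j\le1}\int\left((1-\lambda_j)(Zw)\varphi_j^2-2(Z\varphi_j)\langle\nabla w,\nabla\varphi_j\rangle\right)\Bigg|\le C\tau^{1/8}R^{n-1}.
\end{equation}

We apply this to the vector fields dual to the $\di u_i$, decomposed according to the size of $s$. Put $\vartheta_0:=\vartheta(s)$, and $\vartheta_l:=\vartheta(2^ls)-\vartheta(2^{l-1}s)$ for $l\ge1$. Let $l_0$ be the largest integer with $2^{-24l_0}\ge1/R$. For $0\le l\le l_0$ define
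\[
Z_{l,i}:=4^{-l}\chi\vartheta_l\sum_k(a^{-1})_{ik}\nabla u_k.
\]
As a function of $a$, the matrix $\vartheta_la^{-1}$ is bounded by $C2^l$ and is $C4^l$-Lipschitz. For $l\ge1$ it vanishes on $\{s\ge2^{1-l}\}$. Hence $Z_{l,i}$ is $2^{-24l}$-controlled, by (\ref{eq:nondeg}) and (\ref{eq:V}). Since the $\nabla u_i$ form a basis where $s>0$,
\[
\sum_iZ_{l,i}v_i=n4^{-l}\chi\vartheta_l,\qquad\sum_i(Z_{l,i}\varphi_j)\langle\nabla v_i,\nabla\varphi_j\rangle=4^{-l}\chi\vartheta_l|\nabla\varphi_j|^2.
\]
So (\ref{eq:sumrule}) yields $|\int\chi\vartheta_le_1|\le C4^l2^{-3l}R^{n-1}$, which is summable in $l$.

It remains to consider $\chi(1-\sum_{l\le l_0}\vartheta_l)$. This function vanishes outside $B_{2R}\cap\{s<2^{-l_0}\}$, a set of measure at most $CR^{n-1}$ by (\ref{eq:nondeg}). On that set $|e_1|\le C$ by (\ref{eq:crude}), and the proof is complete.
\end{proof}

\section{Covering by regular balls}\label{sec:cover}

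\begin{definition}[Packings]
Let $X$ be a non-collapsed $\RCD(-(n-1),n)$ space without boundary. A \textit{packing} is a finite family of pairs $(x_\alpha,\rho_\alpha)\in X\times(0,\delta^2]$ such that the balls $B_{\rho_\alpha/5}(x_\alpha)$ are disjoint and $(x_\alpha,R)$ is not regular for any $R\in(\rho_\alpha,\delta^2]$.
\end{definition}

A subfamily of a packing is a packing. So is the family obtained by multiplying all distances by a factor larger than one and discarding the radii which exceed $\delta^2$.

\begin{theorem}[Packing estimate]\label{thm:pack}
Every packing satisfies $\sum_{x_\alpha\in B_1(o)}\rho_\alpha^{n-1}\le C(n)$ for all $o\in X$.
\end{theorem}

The difficulty is that the spaces may collapse. We use dimension reduction for Frostman measures, in the spirit of Furstenberg's microsets \cite{Fu}. The last step adapts the maximal function argument behind the rectifiability theorems of \cite{CC,MN,BPS}.

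\begin{proof}
Consider a sequence of pointed non-collapsed $\RCD(-\epsilon_i,n)$ spaces $(X_i,o_i)$ without boundary. Suppose that each carries a packing with centers in $\bar B_1(o_i)$ and a measure $\nu_i=\sum_\alpha c_\alpha\delta_{x_\alpha}$, such that for all $\alpha$
\begin{equation}\label{eq:bad}
\rho_\alpha\le\epsilon_i,\qquad0\le c_\alpha\le\epsilon_i\rho_\alpha^{n-1},\qquad\nu_i(\bar B_r(x_\alpha))\le r^{q_i}\quad\forall r\ge\rho_\alpha,
\end{equation}
where $\epsilon_i\to0$ and $q_i\to n-1$. If $X_i\to Y$ and $\nu_i\to\nu\ne0$ weakly, we call $(Y,\nu)$ a \textit{bad limit}. Then $Y$ is an $\RCD(0,n)$ space, possibly collapsed, and
\begin{equation}\label{eq:frost}
\nu(B_r(y))\le(2r)^{n-1}\qquad\forall y\in Y,\ \forall r>0.
\end{equation}

\smallskip
\textit{Step 1. If the theorem fails, then a bad limit exists.}

Take packings in unit balls with $\sum\rho_\alpha^{n-1}\to\infty$. For $t\in(0,1)$, at most $Ct^{-n}$ of the radii exceed $t$, and a unit ball is covered by $Ct^{-n}$ balls of radius $t$. Passing to subfamilies, we may thus assume that all radii and the diameter of the set of centers tend to zero, while the sums still diverge.

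Choose $\alpha$ and $r\ge\rho_\alpha$ which maximize $r^{1-n}\sum_{x_\beta\in\bar B_r(x_\alpha)}\rho_\beta^{n-1}$, and let $M_i$ be the maximum. Then $M_i\to\infty$ and $r\to0$. Keep the centers in this ball, rescale it to radius one, and put $c_\beta:=\rho_\beta^{n-1}/M_i$. We obtain probability measures which satisfy the last two conditions in (\ref{eq:bad}) with $q_i=n-1$.

By disjointness, the rescaled radii are at most $10$. So for each $t>0$ the radii larger than $t$ carry mass at most $Ct^{-n}/M_i$. Discarding them, with $t\to0$ slowly, gives a bad limit along a subsequence.

\smallskip
\textit{Step 2. Let $(Y,\nu)$ be a bad limit, and let $A\subset Y$ be compact with $\nu(A)>0$. Then there is a bad limit $(\tilde Y,\tilde\nu)$ such that $\tilde Y$ is a limit of $(Y,r_l^{-1}\dist,y_l)$ with $y_l\in A$ and $r_l\to0$, and every point of $\supp\tilde\nu$ is a limit of points of $A$.}

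Fix $l\ge2$ and a compact set $A_l\subset A$ with $\nu(A_l)>0$ and diameter at most $1/l$. Keep only the centers in slowly shrinking neighbourhoods of $A_l$, so that $\nu_i\to\nu|_{A_l}$. Put $q:=n-1-1/l$, and choose $\alpha$ and $r\ge\rho_\alpha$ which maximize $r^{-q}\nu_i(\bar B_r(x_\alpha))$.

For large $i$ we have $r\le2/l$, and the maximum is at least $\nu(A_l)/2$. By (\ref{eq:bad}) it is also at most $r^{q_i-q}\le r^{1/(2l)}$. Hence both $r$ and the mass of the ball are bounded below independently of $i$. Keep the centers in this ball, rescale it to radius one, and normalize the measure to have mass one. By maximality, the last condition in (\ref{eq:bad}) holds with the exponent $q$.

For a suitable large $i=i(l)$, the first two conditions hold with $1/l$ in place of $\epsilon_i$. We may also arrange that the rescaled space is $1/l$-close to $(Y,r^{-1}\dist,y_l)$ for some $y_l\in A_l$, with all centers $1/l$-close to $A_l$. Now let $l\to\infty$ along a subsequence.

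\smallskip
\textit{Step 3. If a bad limit splits off $\R^k$ with $0\le k\le n-2$, then another one splits off $\R^{k+1}$.}

Write $Y=\R^k\times Y'$, and denote its measure by $\meas$. Every $\tilde Y$ given by Step 2 has the form $\R^k\times\tilde Y'$, so by (S1) it suffices to find a line in $\tilde Y'$. By (\ref{eq:frost}), the measure of a bad limit gives no mass to any slice $\R^k\times\{z\}$. Let
\[
\theta(y):=\lim_{r\to0^+}\meas(B_r(y))/r^n\in(0,\infty].
\]

Suppose first that $\nu(\{\theta<\infty\})>0$. By Egorov's theorem, choose $A$ on which $\meas(B_r(y))/(\theta(y)r^n)\to1$ uniformly. By (S2), every point of $\supp\tilde\nu$ is then a cone vertex of $\tilde Y$. Two of these points lie in different slices. A geodesic between two cone vertices extends to a line, and this line projects to a line in $\tilde Y'$.

Suppose next that $\theta=\infty$ holds $\nu$-a.e. Let $b$ be the distance from a fixed slice. By the Laplacian comparison \cite{G2}, $\Delta b$ is a locally finite measure on $\{b>0\}$. The Vitali covering lemma and (\ref{eq:frost}) show that $\limsup_{r\to0}r^{1-n}|\Delta b|(B_r(y))<\infty$ for $\nu$-a.e.\ $y$. Consequently
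\[
\frac{r|\Delta b|(B_r(y))}{\meas(B_r(y))}\to0\qquad\text{for $\nu$-a.e. }y.
\]
Choose $A\subset\{b>0\}$ on which this convergence is uniform. On the rescaled spaces, the functions $b_l:=(b-b(y_l))/r_l$ satisfy $|\nabla b_l|=1$, and $\Delta b_l\to0$ locally in total variation. Hence $\Delta b_l^2-2\meas\to0$ in the same sense. By the weak $H^{1,2}$-convergence of \cite{AH}, a locally uniform limit $\tilde b$ satisfies $\Delta\tilde b=0$ and $\Delta\tilde b^2=2$. Thus $|\nabla\tilde b|=1$. Since $\tilde b$ does not depend on the $\R^k$-variable, (S1) provides a line in $\tilde Y'$.

\smallskip
\textit{Step 4. No bad limit splits off $\R^{n-1}$.}

We begin with an observation.
\begin{quote}
$(*)$ Let pointed non-collapsed $\RCD(-\epsilon_i,n)$ spaces $(X_i,x_i)$ without boundary converge to $\R^{n-1}\times Y'$, where $\epsilon_i\to0$ and $Y'$ is not a point. Then there is $R\in(0,\delta^2]$ such that $(x_i,R)$ is regular for all large $i$.
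\end{quote}
Indeed, $Y'$ is an $\RCD(0,1)$ space, hence an interval or a circle \cite{KL}. By (S4) it has no endpoint. So the limit is a flat manifold, and $(*)$ follows from volume convergence.

Let $(\R^{n-1}\times Y',\nu)$ be a bad limit. Since $\rho_\alpha\le\epsilon_i$, $(*)$ and the definition of a packing force $Y'$ to be a point. Take harmonic maps $u:B_{20}(o_i)\to\R^{n-1}$ as in (S3), and positive numbers $\gamma_i\to0$ with $\fint_{B_{20}(o_i)}(|a-I|+|\Hess u|^2)\le\gamma_i^2$. Call a center $x_\alpha$ \textit{good} if
\[
r^{3/2}\fint_{B_r(x_\alpha)}|\Hess u|^2\le\gamma_i\qquad\forall r\in[\rho_\alpha,1].
\]
The other centers are covered by balls $B_{5r_\beta}(x_\beta)$, where the $B_{r_\beta}(x_\beta)$ are disjoint and violate this inequality. For large $i$ we have $q_i\ge n-3/2$. By (\ref{eq:bad}) and the Bishop-Gromov inequality, the $\nu_i$-measure of these centers is then at most
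\begin{equation}\label{eq:notgood}
C\sum_\beta r_\beta^{n-3/2}\le C\sum_\beta r_\beta^{-3/2}\frac{\meas(B_{r_\beta}(x_\beta))}{\meas(B_{20}(o_i))}\le C\gamma_i.
\end{equation}

At a good center, the Poincar\'e inequality shows that the means of $|a-I|$ on $B_r(x_\alpha)$ and on $B_{r/2}(x_\alpha)$ differ by at most $C\gamma_i^{1/2}r^{1/4}$. Summing over dyadic scales, we get
\begin{equation}\label{eq:tel}
\fint_{B_r(x_\alpha)}|a-I|\le C\gamma_i^{1/2}\qquad\forall r\in[\rho_\alpha,1].
\end{equation}
We claim that there is $\Lambda$, independent of $i$, such that for all large $i$, all good $x_\alpha$ and all $x_\beta$,
\begin{equation}\label{eq:bilip}
\dist(x_\alpha,x_\beta)\ge\Lambda\rho_\alpha\quad\Longrightarrow\quad|u(x_\alpha)-u(x_\beta)|\ge\tfrac12\dist(x_\alpha,x_\beta).
\end{equation}
Otherwise, along a subsequence, the conclusion fails for pairs whose distances $d_i$ satisfy $\rho_\alpha/d_i\to0$. Since the maps $u$ converge to the coordinates of $\R^{n-1}$, we have $d_i\to0$. Rescale the space and the map by $1/d_i$ around $x_\alpha$. By (\ref{eq:tel}) and (S3), a subsequence converges to a product $\R^{n-1}\times Y''$ and its projection. The factor $Y''$ is not a point, because the projection shortens a unit distance. By $(*)$, the pair $(x_\alpha,Rd_i)$ is regular for large $i$. As $\rho_\alpha<Rd_i\le\delta^2$, this contradicts the definition of a packing, and (\ref{eq:bilip}) is proved.

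For good centers consider the Euclidean balls $D_\alpha:=B_{\rho_\alpha/20}(u(x_\alpha))\subset\R^{n-1}$. Suppose that $D_\alpha$ meets $D_\beta$ with $\alpha\ne\beta$. Since $\dist(x_\alpha,x_\beta)\ge\max\{\rho_\alpha,\rho_\beta\}/5$, the conclusion of (\ref{eq:bilip}) fails for this pair. Hence
\[
\max\{\rho_\alpha,\rho_\beta\}/5\le\dist(x_\alpha,x_\beta)<\Lambda\min\{\rho_\alpha,\rho_\beta\}.
\]
By the doubling property, each $D_\alpha$ meets at most $C(n,\Lambda)$ others. All these balls lie in a fixed bounded set, so $\sum_{\mathrm{good}}\rho_\alpha^{n-1}\le C(n,\Lambda)$. By (\ref{eq:bad}), the good centers have $\nu_i$-measure at most $C(n,\Lambda)\epsilon_i$. Together with (\ref{eq:notgood}) this gives $\nu=0$, a contradiction.

\smallskip
Steps 1, 3 and 4 prove the theorem.
\end{proof}

\section{Sharp Weyl law}\label{sec:proof}
\subsection{Proof of Theorem \ref{thm:main}}

Let $\lambda\ge1$ and $h:=\lambda^{-1/2}$. On the rescaled space $(X,h^{-1}\dist)$, the measure $e_1\di\meas$ coincides with the measure $\lambda^{-1}e_\lambda\di\meas$ of the original space. By (\ref{eq:crude}) on the rescaled space and the Bishop-Gromov inequality,
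\begin{equation}\label{eq:triv}
N(\lambda)\le C\cov(X)\lambda^{n/2},\qquad\int_{B_{2h}(x)}|e_\lambda|\le C\lambda\quad\forall x\in X.
\end{equation}
Since also $\HH^n(X)\le C\cov(X)$, we may assume that $h\le\delta^2$.

Let $\rho(x)$ be the largest $R\in[h,\delta^2]$ for which $(x,R)$ is regular, and put $\rho(x):=h$ if there is none. The Vitali covering lemma gives finitely many points $x_\alpha$ such that, with $\rho_\alpha:=\rho(x_\alpha)$, the balls $B_{\rho_\alpha/5}(x_\alpha)$ are disjoint and the balls $B_{\rho_\alpha}(x_\alpha)$ cover $X$. This family is a packing, so Theorem \ref{thm:pack} gives
\[
\sum_\alpha\rho_\alpha^{n-1}\le C\cov(X).
\]

We form a partition of unity in the manner of Harvey-Polking \cite{HP}. Order the balls so that $\rho_1\ge\rho_2\ge\cdots$. Let $\zeta_\alpha:X\to[0,1]$ be $\rho_\alpha^{-1}$-Lipschitz, equal to $1$ on $B_{\rho_\alpha}(x_\alpha)$ and to $0$ outside $B_{2\rho_\alpha}(x_\alpha)$. With $\zeta_0:=0$, put
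\[
\chi_\alpha:=\max_{\beta\le\alpha}\zeta_\beta-\max_{\beta<\alpha}\zeta_\beta.
\]
Then $\sum_\alpha\chi_\alpha=1$, and $\chi_\alpha$ is $2\rho_\alpha^{-1}$-Lipschitz and vanishes outside $B_{2\rho_\alpha}(x_\alpha)$. We have
\[
\left|\int f\chi_\alpha e_\lambda\right|\le C\lambda(\rho_\alpha/h)^{n-1}.
\]
If $(x_\alpha,\rho_\alpha)$ is regular, this is Theorem \ref{thm:local} on the rescaled space with $R=\rho_\alpha/h$; the curvature assumption holds because $\rho_\alpha\le\delta^2$. Otherwise $\rho_\alpha=h$, and it follows from (\ref{eq:triv}). Summing over $\alpha$, we obtain
\begin{equation}\label{eq:global}
\left|\int fe_\lambda\right|\le C\cov(X)\lambda^{(n+1)/2}.
\end{equation}

Put $N_f(\lambda):=\sum_{\lambda_j\le\lambda}\int f\varphi_j^2$ and $M_f(\lambda):=\int_0^\lambda N_f(t)\di t$. Integration by parts gives
\[
\int fe_\lambda=(n+2)M_f(\lambda)-2\lambda N_f(\lambda)+2\sum_{\lambda_j\le\lambda}\int\varphi_j\langle\nabla f,\nabla\varphi_j\rangle.
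\]
The last term is bounded by $2\sqrt\lambda N(\lambda)$. By (\ref{eq:triv}) and (\ref{eq:global}),
\begin{equation}\label{eq:ode}
\left|(n+2)M_f(\lambda)-2\lambda N_f(\lambda)\right|\le C\cov(X)\lambda^{(n+1)/2}.
\end{equation}
Hence the derivative of $\lambda^{-(n+2)/2}M_f(\lambda)$ is bounded by $C\cov(X)\lambda^{-3/2}$. This function therefore has a limit $\ell$ at infinity, from which it differs by at most $C\cov(X)\lambda^{-1/2}$. Inserting this in (\ref{eq:ode}), we find
\[
\left|N_f(\lambda)-\frac{n+2}{2}\ell\lambda^{n/2}\right|\le C\cov(X)\lambda^{(n-1)/2}.
\]
Finally, the Laplace transform of $\di N_f$ is $\int f(x)p(x,x,t)\di\meas(x)$. Letting $t\to0^+$ and using (\ref{eq:short}) gives
\[
\frac{n+2}{2}\ell=\frac{1}{(4\pi)^{n/2}\Gamma(n/2+1)}\int f=W_n\int f.
\]
This proves (\ref{eq:mainf}), and (\ref{eq:main}) is the case $f\equiv1$. \qed

\begin{proof}[Proof of Corollaries \ref{cor:mfd} and \ref{cor:eig}]
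By Theorem \ref{thm:main} and (\ref{eq:triv}),
\begin{equation}\label{eq:all}
\left|N(\mu^2)-W_n\HH^n(X)\mu^n\right|\le C\cov(X)(1+\mu)^{n-1}\qquad\forall\mu\ge0.
\end{equation}
Corollary \ref{cor:mfd} follows; when the curvature is nonnegative, we first rescale to diameter $1/2$.

Under the assumption of Corollary \ref{cor:eig} we have $\cov(X)\le C\HH^n(X)/v$ and $v\le C$. So (\ref{eq:all}) implies
\[
(\mu-C/v)_+^n\le\frac{N(\mu^2)}{W_n\HH^n(X)}\le(\mu+C/v)^n.
\]
It remains to note that $N(\lambda)\le k<N(\lambda_k)$ for all $\lambda<\lambda_k$.
\end{proof}

\subsection{Convex bodies}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $N_{\mathrm{Dir}}$ and $N_{\mathrm{Neu}}$ be the two counting functions. The double of $\bar\Omega$ is a nonnegatively curved Alexandrov space without boundary, of diameter at most $2D$. Hence it is a non-collapsed $\RCD(0,n)$ space \cite{Pe}. Separating even and odd functions shows that its counting function is $N_{\mathrm{Neu}}+N_{\mathrm{Dir}}$. By (\ref{eq:all}) and scaling, it therefore suffices to prove
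\begin{equation}\label{eq:ND}
0\le N_{\mathrm{Neu}}(1)-N_{\mathrm{Dir}}(1)\le C(1+D)^{n-1}.
\end{equation}
By right continuity we may assume that $1$ lies in neither spectrum.

As in \cite{Fr}, $H^1(\Omega)$ is the direct sum of $H^1_0(\Omega)$ and the space of solutions of $\Delta\psi+\psi=0$. The two summands are orthogonal for the form $\int_\Omega(|\nabla\psi|^2-\psi^2)$. So this form is nonpositive on a space $E$ of solutions with $\dim E=N_{\mathrm{Neu}}(1)-N_{\mathrm{Dir}}(1)$. Let $d$ be the distance from $\partial\Omega$ in $\Omega$, and put $\|\psi\|_*^2:=\int_{\{d<4\}}\psi^2$. We claim that for all $\psi\in E$
\begin{equation}\label{eq:layer}
\int_{\{d<3\}}|\nabla\psi|^2\le C\|\psi\|_*^2,\qquad\sup_{\{d\ge1\}}\psi^2\le C\|\psi\|_*^2.
\end{equation}
In particular $\|\cdot\|_*$ is a norm on $E$.

For the first inequality, take a smooth cut-off $\chi$ with $\|\chi\|_{C^2}\le C$ which is $0$ on $\{d<3\}$ and $1$ on $\{d\ge4\}$. Then $\int\chi(|\nabla\psi|^2-\psi^2)=\frac12\int\psi^2\Delta\chi$. Hence $\int(1-\chi)(|\nabla\psi|^2-\psi^2)\le C\|\psi\|_*^2$, as required.

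For the second, take instead a cut-off $\chi$ which is $0$ on $\{d<1/4\}$ and $1$ on $\{d\ge1/2\}$, and put $w:=\chi\psi\in C_c^\infty(\R^n)$. The computation leading to (\ref{eq:m3}), carried out on $\R^n$ with $u=\mathrm{id}$, $\kappa=\sigma=1$ and $V=0$, gives
\[
\int_{B_{1/2}(x)}w^2\le C\int|\Delta w+w|(|w|+|\nabla w|)\le C\|\psi\|_*^2\qquad\forall x\in\R^n.
\]
Here we used that $\Delta w+w$ is supported in $\{d\le1/2\}$, together with the first inequality. Interior elliptic estimates complete the proof of (\ref{eq:layer}).

By convexity, the $4$-neighbourhood of $\partial\Omega$ in $\R^n$ has volume at most $C(1+D)^{n-1}$. Thus $\{d<1\}$ meets at most $C(1+D)^{n-1}$ cubes $Q$ of a grid with small side length $c(n)$. Let $E'\subset E$ consist of the functions with mean zero on all the corresponding sets $Q\cap\Omega$. These sets are convex. If $c(n)$ is small, the Poincar\'e inequality and (\ref{eq:layer}) give $\int_{\{d<1\}}\psi^2\le\frac12\|\psi\|_*^2$ on $E'$.

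For a $\|\cdot\|_*$-orthonormal basis $\{\psi_i\}$ of $E'$, the second inequality in (\ref{eq:layer}) says that $\sum_i\psi_i^2\le C$ on $\{d\ge1\}$. Therefore
\[
\frac12\dim E'\le\int_{\{1\le d<4\}}\sum_i\psi_i^2\le C(1+D)^{n-1}.
\]
Since $E'$ has codimension at most $C(1+D)^{n-1}$ in $E$, this proves (\ref{eq:ND}).
\end{proof}

\end{document}
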